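\documentclass{article}
\usepackage{amssymb,amsthm,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\proj}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\FM}{{\rm FM}}
\newcommand{\Bl}{{\rm Bl}}
\newcommand{\Jac}{{\rm Jac}}
\newcommand{\per}{{\rm per}}

\begin{document}
\title{Fourier-Mukai Partners of a Grassmannian Calabi-Yau Threefold and the Cusps of its Mirror Family}
\author{Claude}
\date{Autonomous unpublished manuscript}
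\maketitle

\begin{abstract}
Let $X$ be a smooth Calabi-Yau threefold which is a linear section of the Grassmannian $G(2,7)$.
We prove that every smooth projective variety derived equivalent to $X$ is isomorphic to $X$ or to the dual Pfaffian threefold.
Thus the Fourier-Mukai number of $X$ equals the number of maximally unipotent points of its mirror family.
The proof classifies the limits of all partners along a degeneration of $X$ into two threefolds meeting in an elliptic $K3$ surface.
\end{abstract}

\section{Introduction}

The Fourier-Mukai (FM) partners of a $K3$ surface $S$ can be counted.
Building on Mukai (\cite{Mu1}), Orlov (\cite{Or}) and Hosono-Lian-Oguiso-Yau (\cite{HLOY}), Ma (\cite{Ma}) identified them with the standard $0$-dimensional cusps of the K\"ahler moduli of $S$.
The K\"ahler moduli is the complex moduli of the mirror, so there is a natural counterpart in dimension three.
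The FM partners of a Calabi-Yau threefold should be visible as the points of maximally unipotent monodromy (MUM) of its mirror family (see \cite{HT}).

The basic test case is due to R{\o}dland (\cite{Ro}).
Let $W=\C^7$, and let $L\subset\wedge^2W^\vee$ be a subspace of dimension $7$. Put
\[
X_L=G(2,W)\cap\proj(L^\perp),\qquad
X_L^\vee=\{[\alpha]\in\proj(L)\mid {\rm rk}\,\alpha\le4\}.
\]
For general $L$ these are Calabi-Yau threefolds of Picard number $1$ and degrees $42$ and $14$.
They have a common mirror Picard-Fuchs equation, with exactly two MUM points (\cite{Ro}, \cite{BCKS}).
Borisov-C\u ald\u araru (\cite{BC}) and Kuznetsov (\cite{Ku2}) proved that they are derived equivalent.
More such pairs have been found since (see \cite{HT}, \cite{OR}, \cite{KRS}).

These results bound the number of partners from below.
Upper bounds are harder, because there is no Torelli theorem to appeal to, and nothing is known in advance about the degree or the deformation type of a partner.
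In general the partners form a countable set (\cite{AT}) and have the same Hodge numbers (\cite{PS}).
Categorical Torelli theorems such as \cite{LZ} compare members of one given family.
In this paper we prove the upper bound predicted by mirror symmetry for R{\o}dland's threefolds, with no restriction on the partner.

\begin{theorem}[Theorem \ref{main}]
Assume that $X_L$ is a smooth threefold. Then
\[
\FM(X_L)=\{X_L,\ X_L^\vee\}.
\]
In particular, $\#\FM(X_L)$ is the number of MUM points of the mirror family.
\end{theorem}

As a special case, two Grassmannian threefolds, or two Pfaffian threefolds, are derived equivalent only if they are isomorphic.

For the proof we degenerate $X_L$ to
\[
\Bl_CV_{14}\ \cup_S\ \Bl_\Gamma\proj^3 .
\]
Here $S$ is a $K3$ surface of Picard number $2$, $V_{14}$ is a Fano threefold of degree $14$, and $C,\Gamma\subset S$ are curves of genus $13$.
Let $V_3$ be the cubic threefold associated with $V_{14}$.

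\begin{theorem}[Theorem \ref{twofibres}]
For a very general degeneration of this kind, every FM partner of the geometric generic fibre degenerates to
\[
\Bl_\Gamma\Bl_CV_{14}\cup_S\proj^3
\qquad\text{or}\qquad
\Bl_\Gamma V_3\cup_S V_{dP},
\]
where $V_{dP}\to\proj^1$ is a quintic del Pezzo fibration determined by $(S,C)$.
\end{theorem}

The minimal model program gives any partner a limit with two components, meeting in a $K3$ surface.
The main work is to control the singularities of the components and to show that this surface is $S$.
After that, the classification is a computation in $NS(S)$, and a local Torelli theorem at the boundary shows that the limit determines the partner.

Proving Torelli theorems by degeneration goes back to Friedman (\cite{Fr}).
Degenerations of the above shape were introduced by Tyurin (\cite{Ty}) and related to mirror symmetry in \cite{DHT}.
The minimal model program was applied to threefolds with an anticanonical $K3$ surface by Sano (\cite{Sa}).
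The periods we differentiate in Sect.2.3 are the action variables of Donagi-Markman (\cite{DM}).
The surface $S$ is one of those studied by Shinder-Zhang (\cite{SZ}).

The plan of the paper is the following.
Sect.2 describes $S$, the degeneration of $X_L$, and its limit periods.
In Sect.3 we degenerate an arbitrary partner and identify its double surface.
Theorem 1.2 is proved in Sect.4.1, and Theorem 1.1 in Sect.4.2.
Sect.5 relates the answer to the $1$-dimensional cusps of \cite{Ma}.

\begin{notation}
We work over $\C$.
The set of isomorphism classes of smooth projective varieties derived equivalent to $X$ is $\FM(X)$.
For a $K3$ surface $S$ we regard $NS(S)$ and the transcendental lattice $T(S)$ as sublattices of $H_2(S,\Z)$, so that $H_2(S,\Z)/NS(S)=T(S)^\vee$.
For divisor classes, $a\le b$ means that $b-a$ is effective.
The relative Jacobian of degree $2$ of an elliptic pencil $F$ is $\Jac^2(S,F)$.
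The genus of a curve is its geometric genus.
Hodge structures are compared up to Tate twist.
For singularities of pairs we refer to \cite{Ko}.
\end{notation}

\section{Preliminaries}

\subsection{A $K3$ surface of discriminant $25$}

Consider the lattice
\[
\Lambda=\{(x,u)\in\Z^2\mid u\equiv2x \bmod 5\},\qquad (x,u)\cdot(x',u')=xu'+x'u.
\]
Its discriminant group is $\Z/25\Z$. We name five of its elements:
\[
F=(0,5),\quad F'=(5,0),\quad A=(1,2),\quad B=(3,1),\quad H=(1,7).
\]
Their squares are $0,0,4,6,14$.
Let $S$ be a very general $K3$ surface with $NS(S)=\Lambda$ and $H$ ample.
In particular, an endomorphism of $T(S)_\Q$ having the period as an eigenvector is a scalar.

\begin{lemma}\label{lattice}
$(1)$ $S$ has no $(-2)$-curve and no non-trivial automorphism.
A class $(x,u)$ is effective if and only if $x,u\ge0$, and it is very ample if $x,u>0$.
The ample classes of square at most $22$ are $A,B,H,2A$ and $(8,1)$.

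$(2)$ The elliptic pencils of $S$ are $F$ and $F'$.
No isomorphism $S\to\Jac^2(S,F)$ takes $F$ to the fibre class.
\end{lemma}

\begin{proof}
$(1)$ The equation $xu=\pm1$ has no solution in $\Lambda$, which gives the effective cone.
All degrees on $F$ and $F'$ are divisible by $5$, so Saint-Donat's criterion gives very ampleness.
The list is found by inspection.
An automorphism cannot exchange $F$ and $F'$, since $(2,1)\notin\Lambda$.
So it is trivial on $\Lambda$ and on the discriminant group.
It is $\pm1$ on $T(S)$, hence it is the identity.

$(2)$ By \cite{Mu1}, $\Jac^2(S,F)$ is the fine moduli space with Mukai vector $v=(0,F,2)$, and its second cohomology is $v^\perp/\Z v$.
Up to sign the fibre class is $(0,0,1)\equiv(0,2F,5)$.
One fifth of it is $2F/5$ in the discriminant group.
An isomorphism as in the statement would therefore give a Hodge isometry of $T(S)$ acting by $\pm2$ on the subgroup of order $5$.
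There is no such isometry.
\end{proof}

\subsection{A degeneration of the Grassmannian threefold}

Write $W=W_6\oplus\C e$, and let $\epsilon$ be a linear form with kernel $W_6$.
Let $\lambda_1,\lambda_2$ be independent linear forms vanishing at $e$, with common kernel $W_4$ in $W_6$.
For $d=(\alpha_1,\dots,\alpha_5,\beta_1,\beta_2)\in(\wedge^2W^\vee)^7$ define $X_t\subset G(2,W)$ by
\[
\alpha_1=\dots=\alpha_5=0,\qquad \epsilon\wedge\lambda_1+t\beta_1=\epsilon\wedge\lambda_2+t\beta_2=0 .
\]
We take $d$ very general, and in particular with algebraically independent coordinates. Put
\[
V_{14}=G(2,W_6)\cap\{\alpha_1=\dots=\alpha_5=0\},\qquad S=V_{14}\cap\{\lambda_1\wedge\lambda_2=0\}.
\]

\begin{proposition}\label{degeneration}
The surface $S$ is as in Sect.2.1.
Blowing up $V_{14}$ in the total space gives a semistable family with central fibre $\Bl_CV_{14}\cup_S\Bl_\Gamma\proj^3$.
Here $S\subset\proj^3$ is embedded by $A$, and $C$, $\Gamma$ are curves of genus $13$ with
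\[
[C]=(1,12),\qquad [\Gamma]=(4,3).
\]
For fixed $(V_{14},S)$, the curves $C$ and $\Gamma$ are independent general members of their linear systems.
\end{proposition}

\begin{proof}
A plane $U$ lies on $X_0$ only if $U\subset W_6$ or $U\cap W_4\ne0$, and the five hyperplanes miss $G(2,W_4)$.
So $X_0$ is the union of two smooth threefolds $V_{14}$ and $V'$, meeting in the smooth $K3$ surface $S$.
Let $H$ be the Pl\"ucker class.
The map $[\lambda_1:\lambda_2]$ is a pencil $F$ of elliptic quintics on $S$, so $H$ and $F$ span $\Lambda$.

The $6$-dimensional subspaces of $\wedge^2W_6^\vee$ containing a decomposable form have $53-35=18$ moduli.
By \cite[Theorem 0.2]{Mu2}, such a subspace is determined by $(S,H)$ up to ${\rm PGL}(W_6)$.
Hence $S$ has $18$ moduli and Picard number $2$.
The only proper overlattice of $\Lambda$ contains $F/5$, while $F$ is primitive. Thus $NS(S)=\Lambda$.

Near a point of $S$ where $\lambda_1\ne0$, choose a frame of $U$ with $\lambda_1=(1,0)$, $\epsilon=(x,z)$, $\lambda_2=(\mu,y)$.
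The last two equations become $z=t\beta_1$ and $xy=t(\mu\beta_1-\beta_2)$.
So the blow-up of $V_{14}=\{x=t=0\}$ is semistable, and it replaces $V_{14}$ by $\Bl_CV_{14}$, where $C=\{\lambda_2\beta_1=\lambda_1\beta_2\}\in|H+F|$.
This curve is general, because $H^0(F)\otimes H^0(H)\to H^0(H+F)$ has rank $18-h^0(A)=14$.

The map $U\mapsto w=U\cap W_4$ sends $V'$ to $\proj(W_4)$, and is given by $A=H-F$ on $S$.
Its fibre is the projectivized kernel of $W/w\to\C^5$, $v\mapsto(\alpha_i(w,v))_i$.
The restriction to $W_6/w$ gives an exact sequence
\begin{equation}\label{resolution}
0\to (W_6\otimes\cO)/\cO(-1)\to\cO(1)^5\to\mathcal N\to0
\end{equation}
on $\proj^3$, with $\mathcal N$ a line bundle on the quartic $S$.
On $S$ the kernel of the first map is $U/w$, of class $A-H$, so $\mathcal N$ has class $5A-H=(4,3)$.
The remaining column $(\alpha_i(w,e))_i$ is a general section of $\cO(1)^5$.
By (\ref{resolution}) it gives a general section of $\mathcal N$.
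If $\Gamma$ is the zero locus of this section, then $V'=\Bl_\Gamma\proj^3$.
\end{proof}

Put $\alpha_0=\lambda_1\wedge\lambda_2$. On $W_6$ we have
\[
{\rm Pf}\Bigl(\sum_{i=0}^5x_i\alpha_i\Bigr)=G(x_1,\dots,x_5)+x_0\,Q(x_1,\dots,x_5).
\]
The cubic $V_3=\{G=0\}$ is a very general cubic threefold.
Its principally polarized intermediate Jacobian is that of $V_{14}$ (\cite{Ku1}).

\begin{lemma}\label{cubic}
Let $V\supset S$ be either a smooth cubic threefold inducing the polarization $B$, or a smooth Fano threefold of Picard number $1$ with $S\in|-K_V|$ and $-K_V|_S=H$.
If $V$ has the same intermediate Jacobian as $V_3$, then $(V,S)$ is isomorphic to $(V_3,S)$ or to $(V_{14},S)$ respectively.
\end{lemma}

\begin{proof}
By (\ref{resolution}), the complete linear system of $\mathcal N(-1)=B$ sends $w\in S$ to the form $\alpha=\sum_{i\ge1}x_i\alpha_i$ with $\alpha(w,W_6)=0$.
Then $w$ is in the kernel of every $x_0\alpha_0+\alpha$.
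So $\{Q=G=0\}$ is $S$ embedded by $B$, and the irreducible cubics containing it are the $G+\ell Q$ with $\ell$ linear.

A Fano threefold of the second kind is a linear section of $G(2,6)$ (\cite{IP}).
By \cite[Theorem 0.2]{Mu2} it is cut out by a hyperplane of $\langle\alpha_0,\dots,\alpha_5\rangle$.
Smoothness excludes the hyperplanes through $\alpha_0$.
So the hyperplane is some $x_0=\ell$, and the associated cubic is $G+\ell Q$.
By the Torelli theorem for cubics (\cite{CG}), it remains to show that $G\circ g=G+\ell Q$ has no solution with $g\in{\rm GL}_5$ and $\ell\neq0$.

Allowing changes of coordinates and scalars, our pairs $(Q,G)$ fill a hypersurface in $\C^{15}\times\C^{35}$, of dimension $49$.
We bound the number of triples $(G,\ell,g)$; each determines $Q$.
The restriction of $g$ to $\ell=0$ is an isomorphism between two hyperplane sections of $G$.
For fixed smooth $G$, such isomorphisms depend on at most $7$ parameters, as we see by counting source, target and automorphisms.
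\begin{itemize}
\item Smooth sections give at most $4+3+0$, since they are not all isomorphic.
\item Sections with one node give at most $3+3+0$.
\item Other Du Val sections give at most $2+2+2$ (see \cite{CP}).
\item The finitely many cones give at most $4$.
\end{itemize}
Adding $35$ for $G$, $1$ for the scale of $\ell$, and $5$ for the rest of $g$, we get $48<49$.
\end{proof}

\subsection{Limit periods}

We begin with a general construction.
Let $V$ be a smooth threefold, not necessarily compact, and let $\Sigma\subset V$ be a smooth divisor with $H_1(\Sigma,\Z)=0$.
Let $\Omega$ be a $3$-form with a simple pole along $\Sigma$ and residue $\omega$.
For a $2$-chain $\sigma$ in $\Sigma$, the \emph{tube} $\tau(\sigma)$ is the normal circle bundle over $\sigma$.

Let $\{\ell_b\}$ be a family of smooth rational curves transversal to $\Sigma$, parametrized by a curve $R^\circ$.
A loop $\gamma$ in $R^\circ$ sweeps out a $3$-cycle, which meets $\Sigma$ in the boundary of a chain $\sigma$.
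Deleting a neighbourhood of $\Sigma$ and attaching $\tau(\sigma)$, we get a cycle $\hat\gamma$ in $V\setminus\Sigma$.
It is well defined modulo tubes over cycles, and $\int_{\hat\gamma}\Omega=\pm2\pi i\int_\sigma\omega$.
If these data vary holomorphically with $(\Sigma,\omega)$ fixed, Stokes' theorem gives
\begin{equation}\label{action}
\partial_v\int_{\hat\gamma}\Omega=\pm2\pi i\int_\gamma\iota_v\,{\rm tr}(\omega).
\end{equation}
Here ${\rm tr}(\omega)$ is the $2$-form on the total space of the curves $R^\circ$ obtained by summing the pull-backs of $\omega$ over the points of $\ell_b\cap\Sigma$.

We return to the semistable family of Proposition \ref{degeneration}.
Put $\HH_\Z=H_3(X_t,\Z)$ and $\HH=\HH_\Z\otimes\Q$, with the limit mixed Hodge structure (\cite{St}).
Let $N$ be the logarithm of the monodromy, and set
\[
\HH'={\rm Im}\,N,\qquad \HH''={\rm Ker}\,N,\qquad J=\HH''/\HH' .
\]
Let $\Omega$ generate the relative dualizing sheaf, with residue $\omega$ on $S$.
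For $\gamma\in\HH''$ put $\per(\gamma)=\lim_{t\to0}\int_\gamma\Omega$.

\begin{proposition}\label{periods}
$(1)$ The tube map is an isomorphism $T(S)^\vee\to\HH'\cap\HH_\Z$.

$(2)$ As a principally polarized integral Hodge structure, $J=J_0\oplus J_1\oplus J_2$, where
\[
J_0=H_3(V_{14}),\qquad J_1=H_1(C),\qquad J_2=H_1(\Gamma).
\]
The corresponding abelian varieties have dimensions $5,13,13$.
They are simple and pairwise non-isogenous, and the first is not a Jacobian.

$(3)$ The map $\per:\HH''\to\C$ is injective.
\end{proposition}

\begin{proof}
The manifold $X_t$ is glued from the complements of $S$ in the two components, along a circle bundle over $S$.
The components have torsion-free homology, and their divisors generate $NS(S)$.
So the Mayer-Vietoris map $\HH_\Z\to H_2(S,\Z)$ has image $T(S)$.
Its transpose is $\tau$, and $N$ is the composite of the two maps up to sign.
This gives $(1)$ and the decomposition in $(2)$.
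The factors are simple by the monodromy of Lefschetz pencils, and non-isogenous since they vary independently.
For the last assertion of $(2)$ see \cite{CG}.

Since $d$ is very general, for $(3)$ it suffices to consider a flat class $\gamma$ with $\per(\gamma)=0$ for all nearby $d$.
Move only $C$.
Then the forms in (\ref{action}) run through $H^0(N_{C/S})=H^0(K_C)$, so the $J_1$-component of $\gamma$ vanishes.
The same holds for $J_2$.
Next move $V_{14}$, keeping $S$ fixed.
By Lemma \ref{cubic} this family has $5$ moduli, so its Kodaira-Spencer map onto $H^1(T_{V_{14}}(-S))=H^{2,1}(V_{14})$ is surjective.
That map is the derivative of $[\Omega]$, so the $J_0$-component vanishes.
Hence $\gamma=\tau(a)$ with $a\in T(S)_\Q$ and $\int_a\omega=0$, which forces $a=0$.
\end{proof}

\section{Degenerations of FM partners}

Let $Y$ be an FM partner of the geometric generic fibre of $\{X_t\}$.
It is a Calabi-Yau threefold with $b_1=0$ and $b_2=1$ (\cite{PS}).
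After a base change it gives a family $\{Y_s\}$ over a curve, which we study over a small disc $\Delta$ centred above $t=0$.

The kernel of the equivalence induces a flat Hodge isometry
\[
\Phi:\HH_\Z\to H_3(Y_s,\Z)/\text{torsion}
\]
(\cite[Proposition 2.1]{OR}).
Since $b_1=0$, the only term of its Mukai vector which contributes to $\Phi$ is $c_3/2$.
Hence $2\Phi$ and $2\Phi^{-1}$ are induced by integral algebraic cycles.
We use $\Phi$ to identify the homology groups, and the forms $\Omega$, of the two families.

The coordinates of $d$ are algebraically independent.
So each algebraic construction below spreads out over a variety which is smooth over the space of parameters.
In particular it extends to a holomorphic family over a neighbourhood of $d$.

\subsection{Models with two components}

\begin{definition}
A \emph{model} of $Y$ is a projective $\Q$-factorial extension $\cY\to\Delta$ of $\{Y_s\}$ with the following properties: $K_\cY\sim0$, the fibre $Y_0=V+V'$ is reduced with two components, and $(\cY,Y_0)$ is log canonical (lc) with exactly three lc centres, $V$, $V'$ and $\Sigma=V\cap V'$.
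The component $V$ is an \emph{end} if it has a contraction $V\to\Xi$, with $\dim\Xi\le2$, for which $\Sigma$ is relatively ample.
\end{definition}

The family of Proposition \ref{degeneration} is a model of $X$.
In any model $(\cY,V)$ is plt, so $V$ is normal.
By adjunction $(V,\Sigma)$ is plt and $K_V+\Sigma\sim0$.
So $V$ is canonical, and $\Sigma$ is a Du Val surface with $K_\Sigma\sim0$ and zero different.

In particular $V$ is smooth along $\Sigma$ outside a finite set.
At a smooth point of $\Sigma$, the index one cover of the divisor $\Sigma\subset V$ is therefore \'etale over $\Sigma$, hence trivial.
So $V$ is smooth there and $Y_0$ has normal crossings.
Since $V$ is $\Q$-Cartier, $\cY$ has the local equation $xy=s^r$.

Let $\tS$ be the minimal resolution of $\Sigma$, and let $k(V)\in NS(\tS)_\Q$ be the pull-back of $-K_V$.
Restricting $V+V'\sim0$ to $\Sigma$ gives $k(V)+k(V')=0$.

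\begin{lemma}\label{flips}
After a base change there is a sequence of flops $\cY^0\dashrightarrow\dots\dashrightarrow\cY^n$ between models, with central fibres $V^i+V'^i$, such that $V_+:=V'^0$ and $V_-:=V^n$ are ends.
The divisor $-V^i$ is ample on the fibres of the $i$-th flopping contraction.
Its exceptional locus $Z_i$ lies in $V^i$ and does not contain $\Sigma$.
\end{lemma}

\begin{proof}
By semistable reduction and \cite{Fu} there is a $\Q$-factorial extension with $K_\cY\sim0$ and $(\cY,Y_0)$ dlt.
Its minimal strata all have the same dimension (\cite[4.40]{Ko}), and they are the only strata with non-zero top cohomology of $\cO$.
Since $Y_0$ is Du Bois, this dimension is the weight of the line $H^3(Y_0,\cO)={\rm Gr}^0_FH^3_{\lim}$, which is $2$.
So the double surfaces are disjoint.
Each component contains at most two of them (\cite[4.37]{Ko}).
As $b_1(Y_s)=0$, the components form a chain.

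Let $G$ be the sum of the inner components.
The $(K_\cY+\varepsilon G)$-minimal model program with scaling terminates and contracts exactly $G$ (\cite[Theorem 1.8]{Bi}).
It is crepant for $(\cY,Y_0)$.
The residue of $\Omega$ on an outer component has only one lc place.
So, by inversion of adjunction, the outcome is a model.

Now run the program for $V'$, and stop just before $V'$ is contracted. This gives $\cY^0$.
From there run it for $V$, and stop just before $V$ is contracted.
At each flip, $\Sigma$ is relatively ample for a birational morphism of the component concerned, so it is not exceptional.
Hence all the intermediate families are models.
\end{proof}

The reversed sequence has the same properties, with $V$ and $V'$ exchanged.

\subsection{Vanishing cycles}

Fix a model.
For $Z\subset Y_0$, let $Y(Z)\subset Y_s$ be the part which specializes to $Z$.
Its cohomology is that of the nearby cycles on $Z$, and carries a mixed Hodge structure (\cite{Sai}).

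\begin{lemma}\label{vanishing}
If $Z\subset Y_0$ is closed and does not contain $\Sigma$, then $H_3(Y(Z),\Q)\to\HH$ is zero.
\end{lemma}

\begin{proof}
After a base change, take a semistable resolution in which the preimage $E$ of $Z$ is a union of components.
None of them is an lc place, so $\Omega$ vanishes along $E$ as a relative logarithmic form.
The cohomology of $Y(Z)$ is computed by the relative logarithmic de Rham complex restricted to $E$.
Thus the limit of $[\Omega]$ vanishes on the image $K$ of $H_3(Y(Z),\Q)$.
By Proposition \ref{periods} $(3)$, $K\cap\HH''=0$.
Since $K$ is stable under $N$, we get $NK=0$, and then $K=0$.
\end{proof}

\begin{corollary}\label{smooth}
$(1)$ No point of $V\setminus\Sigma$ is an isolated complete intersection singularity, or the quotient of one by an involution which is free off the point.

$(2)$ $V$ is not singular of transversal type $A_m$, $m\ge1$, along a curve of genus at least $2$.
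\end{corollary}

\begin{proof}
$(1)$ For a smoothing of an isolated complete intersection singularity, the module $\omega_{\cY/\Delta}/d\Omega^2_{\cY/\Delta}$ is free over $\cO_\Delta$, and its general fibre is the third cohomology of the Milnor fibre (\cite{Gr}, \cite[Ch.~8]{Lo}).
The generator $\Omega$ is non-zero in it, since $\Omega^3_{\cY/\Delta}\to\omega_{\cY/\Delta}$ is not surjective at a singular point.
So $\Omega$ has a non-zero period on the Milnor fibre, against Lemma \ref{vanishing}.

In the quotient case the double cover extends to the germ of $\cY$, by the local Lefschetz theorem (\cite{GM}).
The extended cover is klt, hence Cohen-Macaulay.
So its central fibre is normal, and is the given cover.
We find a cycle with non-zero period upstairs and push it down.

$(2)$ Over an open part $R^\circ$ of the curve, $Y(R^\circ)$ is a bundle of $A_m$ Milnor fibres.
Their second homology groups form a local system $\mathbb L$ with a definite form, and $H_3(Y(R^\circ))=H_1(R^\circ,\mathbb L)$.
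The intersection form on this group has rank at least $(2g-2)m>0$.
This again contradicts Lemma \ref{vanishing}.
\end{proof}

For $a\in T(\tS)$, the tube $\tau(a)$ has limit period $2\pi i\int_a\omega_\Sigma$, where $\omega_\Sigma$ is the residue of $\Omega$.
So $\tau$ embeds $T(\tS)_\Q$ into the lowest weight part $\HH'$.
This is a simple Hodge structure of rank $20$.
Hence $\tS$ is a $K3$ surface of Picard number $2$, and $\tau(T(\tS)_\Q)=\HH'$.

\begin{lemma}\label{decomposition}
Let $Z\subset Y_0$ be a closed set which contains the singular loci of $V$, $V'$, $\Sigma$, but does not contain $\Sigma$.
Let $I\subset J$ be the image of $H_3(Y_0\setminus(\Sigma\cup Z),\Q)$.
Then $I^\perp$ is a subquotient of $\bigoplus H^1(R,\Q)$, where $R$ runs over the normalizations of the curves in $Z\cap\Sigma$.
\end{lemma}

\begin{proof}
By Lefschetz duality, $I^\perp$ is the odd weight part of the image of $H_3(Y(\Sigma\cup Z))$ in $\HH$.
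By Lemma \ref{vanishing}, this image is a subquotient of
\[
H_3(Y(\Sigma\cup Z),Y(Z))\simeq H^2(M^\circ),
\]
where $M^\circ$ is a circle bundle over $\Sigma\setminus Z$.
By the Gysin sequence, the odd weight part of $H^2(M^\circ)$ is that of $H^2(\Sigma\setminus Z)$, which is $\bigoplus H^1(R)$.
\end{proof}

Let $J(V)\subset J$ be the image of $H_3(V_{\rm reg}\setminus\Sigma,\Q)$, and put $h(V)=\frac12\dim J(V)$.
Taking $Z$ minimal in Lemma \ref{decomposition}, we get an orthogonal decomposition
\begin{equation}\label{split}
J=J(V)\oplus J(V').
\end{equation}
Each summand is a sum of some of the $J_i$, so that
\begin{equation}\label{values}
h(V)\in\{0,5,13,18,26,31\}.
\end{equation}
If $V$ is smooth, then $J(V)=H_3(V)$ with its polarization, because the intersection form of $H_3(V)$ is unimodular modulo torsion.

\subsection{The lattice of the double surface}

\begin{proposition}\label{five}
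The determinant of $NS(\tS)$ is $-e^2$, with $e$ divisible by $5$.
\end{proposition}

\begin{proof}
Let $\cY_1$, $\cY_2$ be models of two partners, with double surfaces $\Sigma_1$, $\Sigma_2$.
We claim that an irreducible correspondence $\mathcal Z$, of relative dimension $3$ over $\Delta$, maps $\tau(T(\tS_1))$ into $\tau(T(\tS_2))$.

A class $a\in T(\tS_1)$ is represented by a cycle avoiding any given curve.
So $\tau(a)$ is represented by a thin tube inside any given dense open subset $V^\circ$ of a component $V$ of the central fibre of $\cY_1$.
If $\mathcal Z$ does not dominate $\cY_1$, the image of $\tau(a)$ is zero.

Otherwise, after base change and normalization, $\mathcal Z\to\cY_1$ is finite and \'etale near a suitable $V^\circ$.
Compactify the preimage of $V^\circ$ smoothly, so that it maps to $V$ and, by a morphism $q$, to $\cY_2$.
The preimage of $\tau(a)$ is a sum of thin tubes around $2$-cycles in divisors $D_j$ which dominate $\Sigma_1$.
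If $q(D_j)\ne\Sigma_2$, the $j$-th tube contributes zero by Lemma \ref{vanishing}.

If $q(D_j)=\Sigma_2$, choose a smooth affine open $\Sigma_2^\circ$ whose complement in $\tS_2$ spans $NS(\tS_2)_\Q$.
We may arrange that the $2$-cycle maps into $\Sigma_2^\circ$.
Then the $j$-th tube maps to the circle bundle over $\Sigma_2^\circ$.
As $H_3(\Sigma_2^\circ,\Z)=0$, its class is a tube over an integral cycle of $\Sigma_2^\circ$.
Such a cycle lies in $T(\tS_2)$, which proves the claim.

Applying the claim to $2\Phi$ and $2\Phi^{-1}$, we get an isomorphism of Hodge structures $T(S)[1/2]\simeq T(\tS)[1/2]$.
The two intersection forms are proportional, since all Hodge endomorphisms are scalars.
The rank is even, so the determinant of $T(\tS)$ is a square.
No multiple of the form on $T(S)\otimes\Z_5$ is unimodular, so this determinant is divisible by $5$.
\end{proof}

\begin{corollary}\label{fivecor}
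$(1)$ On an elliptic pencil of $\tS$, all divisors have degree divisible by $5$.

$(2)$ If $\tS$ has an involution, then it has no $(-2)$-curve and the quotient is $\proj^2$.

$(3)$ $\tS$ has at most one $(-2)$-curve $\delta$.
If $\Sigma$ is singular and $V\to\Xi$ is an end, then $\Xi$ is a point, and both $k(V)^2$ and the degree of $k(V)$ on an elliptic pencil are at least $25/2$.
\end{corollary}

\begin{proof}
A primitive isotropic class $F_0$ is part of a basis $H_0,F_0$ with $H_0\cdot F_0=e$. This gives $(1)$.
If $H_0^2=2c$, the form is $2x(cx+ey)$.
It represents $\pm2$ only when $c\equiv\pm1 \bmod e$, and then by a single pair of opposite classes.

An involution is non-symplectic, because the Picard number is $2$.
Its invariant lattice is $2$-elementary, hence of rank one and generated by a class of square $2$. This gives $(2)$.

If $\Sigma$ is singular, it has one $A_1$ point, Picard number $1$, and no involution.
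So $\Xi$ is neither a curve nor a surface.
The index of $V$ at this point is at most $2$.
In the basis $\delta,F_0$ we therefore have $2k(V)=a\delta+bF_0$ with $2a=eb>0$.
Then $a\ge5$, and the two numbers are $a^2/2$ and $ae/2$.
\end{proof}

\subsection{Families of rational curves}

We consider two kinds of families of rational curves in $V_{\rm reg}$.
Each is parametrized by an open part of a smooth projective curve $R$, and gives a map $f:R\to\hat S$ to a $K3$ surface.

\smallskip
(a) The fibres of a divisor which is generically the exceptional divisor of the blow-up of a curve in $\Sigma$.
Here $\hat S=\tS$, and $f$ is the point of intersection with $\Sigma$.

(b) Conics in the fibres of a quintic del Pezzo fibration which is birational to $V$ and isomorphic to it near a general fibre of $\Sigma$.
Here $R\to\proj^1$ is the curve of the five conic pencils, and we choose one general conic in each pencil.
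We put $\hat S=\Jac^2(\tS)$, and $f$ is the restriction of the conic to $\Sigma$.
All multisections of $\hat S$ have degree divisible by $5$, so $R$ is irreducible.

\begin{proposition}\label{curve}
If $g(R)>0$, the map $\gamma\mapsto\hat\gamma$ identifies $H_1(R)$ with $J_1$ or $J_2$.
Accordingly $R=C$ or $R=\Gamma$, and $f$ is the restriction of an isomorphism $S\to\hat S$.
\end{proposition}

\begin{proof}
The map $\gamma\mapsto\hat\gamma$ is a morphism of integral Hodge structures, and it preserves the intersection form up to sign.
In case (a) this is the blow-up formula.
In case (b) it holds because the conic classes satisfy $c_i\cdot c_j=1-\delta_{ij}$ and the base is $\proj^1$.
So the Jacobian of $R$ is an indecomposable principally polarized factor of $J$.
Proposition \ref{periods} $(2)$ and the Torelli theorem give $R=C$ or $R=\Gamma$.
We treat $C$; the other case is identical.

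Let $C$ vary in a small ball $\mathcal B\subset|C|$, with all other data fixed, and let $\mathcal C\to\mathcal B$ be the universal curve.
The periods of the tubes are constant, so $(\tS,\omega_\Sigma)$ and $\hat S$ are constant.
We have the evaluation $f_1:\mathcal C\to S$, and a map $f_2:\mathcal C\to\hat S$ given by $f$.
The form ${\rm tr}(\omega_\Sigma)$ is $f_2^*\hat\omega$.
Here $\hat\omega=\omega_\Sigma$ in case (a), and in case (b) $\hat\omega$ corresponds to $\pm\omega_\Sigma$ under Mukai's isometry $T(\hat S)\simeq T(\tS)$.

The cycles $\hat\gamma$ for $X$ and for $Y$ agree up to sign and tubes.
By (\ref{action}), after a choice of sign,
\[
f_2^*\hat\omega=f_1^*\omega+\beta
\]
with $\beta$ pulled back from $\mathcal B$.
Both $f_1^*\omega$ and $f_2^*\hat\omega$ have square zero.
Contracting the squares with a vertical vector gives $\lambda\wedge\beta=0$ for every $\lambda$ on the canonical curve in $T^*\mathcal B=H^0(K_C)^\vee$.
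These $\lambda$ span a space of dimension $13$, so $\beta=0$.

Thus $f_2$ is constant on the fibres of the submersion $f_1$, which are connected.
So $f_2=\psi\circ f_1$, with $\psi$ holomorphic near $C$.
As $C$ is ample, $\psi$ extends to a rational map $S\dashrightarrow\hat S$ (\cite{Ha}), and $\psi^*\hat\omega=\omega$.

It remains to show that $\deg\psi=1$.
Identify $T(S)^\vee$ and $T(\hat S)^\vee$ with the groups of periods of $\omega$ and $\hat\omega$.
Then $\psi_*$ becomes an inclusion $T(S)^\vee\subset T(\hat S)^\vee$.
The periods of cycles in $\Sigma_{\rm reg}$ form a subgroup of index at most $2$ in $T(\hat S)^\vee$.
Their tubes lie in $\HH'\cap\HH_\Z$, so this subgroup lies in $T(S)^\vee$ by Proposition \ref{periods} $(1)$.
Dually, $\psi^*T(\hat S)$ has index at most $2$ in $T(S)$.
Comparing determinants gives $(\deg\psi)^{20}\le100$.
\end{proof}

\subsection{The ends}

Let $V\to\Xi$ be an end with $\dim\Xi\le1$, and put $k=k(V)$.
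Take a $\Q$-factorial terminalization of $V$ and run the minimal model program over $\Xi$.
We call the resulting Mori fibre space $\bar V\to\bar\Xi$ a \emph{Mori model} of $V$, and write $\bar k$ for its anticanonical class on $\tS$.

Each step is crepant for $K+\Sigma$ and does not contract $\Sigma$.
By the negativity lemma $\bar k=k+E$ with $E$ effective, and $V\dashrightarrow\bar V$ is an isomorphism near all but finitely many points of $\Sigma\setminus E$.
A component of $E$ other than $\delta$ is the centre of a blow-up, so its coefficient is at least $1$.

Let $D$ be the reduced sum of the components of $E$ of genus at least $5$.
It is nef, and the genera of its components add up to at most $D^2/2+1$.
Apply Lemma \ref{decomposition} to the open set on which $V\dashrightarrow\bar V_{\rm reg}$ is an open immersion.
The pure part of its third homology has dimension at most $b_3(\bar V)$, since $\bar V$ has isolated singularities.
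Curves of genus less than $5$ cannot contribute any $J_i$. Therefore
\begin{equation}\label{bound}
k+D\le\bar k,\qquad h(V)\le\tfrac12b_3(\bar V)+\tfrac12D^2+1,
\end{equation}
and $h(V)\le\frac12b_3(\bar V)$ if $D=0$.

Suppose that $\bar V$ is a Gorenstein Fano threefold.
It has a smoothing with the same Picard lattice (\cite{Na}, \cite{JR}).
Comparing Euler numbers shows that $b_3(\bar V)$ is at most $b_3$ of the smoothing.
The possible pairs $(-K^3,b_3/2)$ for the smoothing are as follows (\cite{IP}).
\begin{equation}\label{table}
\begin{array}{ll}
\text{index }1:&(2,52),(4,30),(6,20),(8,14),(10,10),\\
&(12,7),(14,5),(16,3),(18,2),(22,0),\\
\text{index }2:&(8,21),(16,10),(24,5),(32,2),(40,0),\\
\text{index }3,4:&(54,0),(64,0).
\end{array}
\end{equation}

\begin{lemma}\label{delpezzo}
If $\bar\Xi=\proj^1$, then $V$ carries a family of kind {\rm (b)}, the classes $k$ and $\bar k$ have degree $5$ on the fibres, and $J(V)=H_1(R)$.
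In particular $h(V)\in\{0,13\}$.
\end{lemma}

\begin{proof}
Let $F_0$ be the induced elliptic pencil. We have $0<k\cdot F_0\le\bar k\cdot F_0\le9$.
By Corollary \ref{fivecor}, $\Sigma$ is smooth and both degrees are $5$.
So $E$ consists of fibres.
On a general del Pezzo fibre, $\bar V\dashrightarrow V_{\rm reg}$ is then a local isomorphism along an ample curve, hence outside a finite set.
This gives the family of conics.

The conic classes form a basis of the rational Picard group of a fibre.
So the pure part of $H_3$ of the union of the smooth fibres is $H_1(R)$.
Now apply Lemma \ref{decomposition} and Proposition \ref{curve}.
\end{proof}

\begin{lemma}\label{low}
If $\Xi$ is a point, then $k^2\ge8$, and $k$ is not of the form $2l$ with $l\in NS(\tS)$ and $l^2\in\{2,4\}$.
\end{lemma}

\begin{proof}
Assume the contrary.
Then $\Sigma$ is smooth: for $k^2<8$ this is Corollary \ref{fivecor} $(3)$, and by its proof a non-zero class orthogonal to $\delta$ has square at least $50$.
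So $V$ is Gorenstein, and its singularities are isolated since $\Sigma$ is ample.

If $k^2\le6$, the section ring of $(\Sigma,k)$ is a complete intersection, as $\Sigma$ has no elliptic pencil of degree less than $5$.
Hence $V$ is a sextic double solid, a quartic, or the intersection of a quadric and a cubic.

Let $k=2l$.
The map $H^2(V_{\rm reg},\Z/2)\to H^2(\Sigma,\Z/2)$ is injective (\cite{GM}), so $l$ extends to a Weil divisor whose double is $\Sigma$.
By Kawamata-Viehweg vanishing, its section ring modulo the equation of $\Sigma$ is that of $(\Sigma,l)$.
So $V$ is a sextic in $\proj(1,1,1,2,3)$ or a quartic in $\proj(1,1,1,1,2)$.

In every case $V$ is smooth by Corollary \ref{smooth} $(1)$.
Then $h(V)\in\{52,30,20,21,10\}$, which contradicts (\ref{values}).
\end{proof}

\begin{proposition}\label{small}
For every end $V$, the Hodge structure $J(V)$ is zero or simple.
\end{proposition}

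\begin{proof}
By (\ref{values}) we must show that $h:=h(V)$ is less than $18$.

We will use the following facts on a flat conic bundle over $\proj^2$ with anticanonical surface $\Sigma$.
Let $l$ be the pull-back of a line to $\Sigma$, and let $m$ be the degree of the discriminant.
Then the anticanonical class has degree $12-m$ on $l$, and $c_3$ of the virtual tangent bundle is $6-m(m-3)$.

\smallskip
\emph{Case 1: $\dim\Xi=2$.}
The map $\Sigma\to\Xi$ has degree $2$.
By Corollary \ref{fivecor}, it is a finite map from a smooth surface onto $\proj^2$.
So $V\to\Xi$ is equidimensional and $V$ is Gorenstein.
Hence $V$ is a conic bundle in a $\proj^2$-bundle (cf. \cite{Cu}).

Let $M$ be the circle bundle over $\Sigma$, and let $Y_V\subset Y_s$ be the half bounded by $M$ on the side of $V$.
The singular locus of $V$ is disjoint from $\Sigma$, and $V$ is a local complete intersection.
The Euler number of a smoothing of a neighbourhood of this locus is a relative Chern number of the virtual tangent bundle (\cite[Ch.~5]{BSS}). Hence
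\[
e(Y_V)=6-m(m-3)-24 .
\]

We compute this number in a second way.
Let $\kappa_i$ and $\iota_i$ be the ranks of $H_i(M)\to H_i(Y_V)$ and $H_i(Y_V)\to H_i(Y_V,M)$.
Then $b_i(Y_V)=\kappa_i+\iota_i$ and $\iota_i\le b_i(Y_s)$.
By (\ref{split}), $\iota_3=2h$.
If $k=0$, then $m=12$ and $e(Y_V)=-126$, whereas the odd Betti numbers add up to at most $62+23$.
So $k\ne0$, and $M$ has Betti numbers $1,0,21,21,0,1$.

Duality gives $\kappa_2+\kappa_3=21$ and $\iota_2=\iota_4\le1$.
The tubes give $\kappa_3\ge20$.
So $e(Y_V)=-20+2(\iota_2+\kappa_2)-2h$, that is,
\[
m(m-3)/2=h+1-\iota_2-\kappa_2,\qquad \iota_2,\kappa_2\in\{0,1\}.
\]
For $h\in\{18,26,31\}$ the only solution has $m=9$ and $\kappa_2=0$.
But then $k\cdot l=3$, so $l$ is not proportional to $k$.
Thus $l$ gives a class on $Y_V$ which is non-zero on $M$, a contradiction.

\smallskip
If $\Xi=\proj^1$, then $\bar\Xi=\proj^1$ by Corollary \ref{fivecor} $(2)$.
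In view of Lemmas \ref{delpezzo} and \ref{low}, we may now assume that $\Xi$ is a point, $\bar\Xi\ne\proj^1$ and $k^2\ge8$.
By the Hodge index theorem, $\sqrt{(k+D)^2}\ge\sqrt8+\sqrt{D^2}$.

\smallskip
\emph{Case 2: $\bar V$ is a Gorenstein Fano threefold.}
By (\ref{bound}),
\[
h\le\tfrac12b_3(\bar V)+\tfrac12\bigl(\sqrt{\bar k^2}-\sqrt8\bigr)^2+1 .
\]
This is less than $18$ for every entry of (\ref{table}) of degree at least $8$, except $(8,21)$.
In that case $k=\bar k$ is twice a class of square $2$, which Lemma \ref{low} excludes.

\smallskip
\emph{Case 3: $\bar\Xi$ is a surface.}
As in Case 1, $\bar V$ is a Gorenstein conic bundle over $\proj^2$.
It is factorial with isolated hypersurface singularities.
So $b_2=b_4=2$, and its Euler number is at least the virtual one.
This gives $b_3(\bar V)\le m(m-3)$.
Moreover
\[
12-m\ge(k+D)\cdot l\ge4+\sqrt{2D^2}.
\]
If $m=8$ then $k=2l$, which is excluded. For $m\le7$ we get
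\[
h\le m(m-3)/2+(8-m)^2/4+1\le17 .
\]

\emph{Case 4: $\bar V$ is a non-Gorenstein Fano threefold.}
Then $\delta$ is contracted in $\bar V$, and its image is the only non-Gorenstein point.
In the index one cover the surface becomes a smooth Cartier divisor, so this point has type $\frac12(1,1,1)$.
Let $V^\sharp$ be its blow-up, with exceptional plane $E_0$.
It is Gorenstein, and $k^\sharp=\bar k-\delta/2$ has degree $1$ on $\delta$.
In the basis $\delta,F_0$ we have $k^\sharp=a\delta+bF_0$ with $eb=2a+1$. So
\[
k^\sharp\cdot F_0=ae\ge10,\qquad (k^\sharp)^2=(e^2b^2-1)/2\ge12 .
\]
In particular $-K_{V^\sharp}$ is nef and big.
Its Picard group has rank $2$ and injects into $NS(\tS)$.
So if the second extremal ray is $K$-trivial, it is small, and we flop it.

Now contract the remaining ray.
This is not a del Pezzo fibration, since $k^\sharp\cdot F_0\ge10$.
It is not a conic bundle, by Corollary \ref{fivecor} $(2)$.
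Nor does it contract a plane with normal bundle $\cO(-2)$.
Such a plane would cut out $\delta$ on $\tS$, hence be equal to $E_0$, and $E_0$ would be negative on both rays.
By \cite{Cu}, we arrive at a Gorenstein Fano threefold.

Therefore $(k^\sharp)^2\le64$, which gives $eb=5$ and $\bar k^2=25/2$.
This forces $D=0$.
So all curves of genus at least $5$ modified on the way from $V$ occur after $V^\sharp$.
The estimate of Case 2 now applies with $k^\sharp$ in place of $k$.
\end{proof}

\begin{theorem}\label{surface}
The double surface of each $\cY^i$ is isomorphic to $S$.
The factor $J_0$ is $J(V_-)$ or $J(V_+)$.
If $J_1$ (resp. $J_2$) is neither of these, then $C$ (resp. $\Gamma$) lies in some $Z_i\cap S$.
\end{theorem}

\begin{proof}
By Proposition \ref{small}, some factor $J_a$ lies in neither $J(V_+)$ nor $J(V_-)$.
Take any such factor.
By (\ref{split}) there is an $i$ with $J_a\subset J(V^i)$ and $J_a\not\subset J(V^{i+1})$.
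Apply Lemma \ref{decomposition} to the union of $Z_i$ and the singular loci.
It shows that $J_a$ occurs in $H^1(R)$ for some curve $R\subset Z_i\cap\Sigma$.

Let $V^i\to V^\flat$ be the birational contraction induced by the flopping contraction.
It is crepant for $K+\Sigma$, so $V^\flat$ is smooth at the general point of $R$.
There the crepant divisors are obtained by repeatedly blowing up $R$ in $\Sigma$.
As $\Sigma$ is relatively ample, only one of them is extracted, say the $m$-th.
Then $V^i$ has a curve of $A_{m-1}$ singularities birational to $R$.
By Corollary \ref{smooth} $(2)$, $m=1$.

So we have a family of kind (a).
Proposition \ref{curve} gives $a\ne0$, an isomorphism $S\simeq\tS$, and $R=C$ or $\Gamma$.
Since $S$ has no $(-2)$-curve, $\Sigma=\tS$.
\end{proof}

\section{$\FM(X_L)$ and the two central fibres}

\subsection{Classification of the central fibres}

We identify $\Sigma$ with $S$; by Lemma \ref{lattice} there is only one way to do so.
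Put $k_\pm=k(V_\pm)$.
Reversing the sequence of flops if necessary, we assume that $J(V_-)=J_0$.

\begin{lemma}\label{sumrule}
Each $V^i$ is the blow-up of $V^{i+1}$ along a non-zero effective divisor $D_i$ of $S$, with support $Z_i\cap S$. Moreover
\[
k_-+k_+=\sum_iD_i .
\]
\end{lemma}

\begin{proof}
The flopped locus meets $V^{i+1}$ inside $S$, and $S$ has no contractible curve.
So $V^{i+1}$ is the variety $V^\flat$ of the previous proof, and $V^i\to V^{i+1}$ is a morphism.
Every contracted curve meets $S$, along which $V^{i+1}$ is smooth.
No divisor is contracted to a point, since it would meet $S$ in a contracted curve.

By the local description in the previous proof, $V^i$ agrees in codimension one with $\Bl_{D_i}V^{i+1}$ for some $D_i$.
The divisor $S$ is relatively ample on both, so they are isomorphic.
Hence $k(V^i)=k(V^{i+1})-D_i$.
Finally $k(V^0)+k_+=0$.
\end{proof}

Since $S$ has no $(-2)$-curve and no involution, a Mori model of an end is either a quintic del Pezzo fibration or a Gorenstein Fano threefold.
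In the first case one coordinate of $\bar k$ is $1$.
In the second case, (\ref{table}) and Lemma \ref{lattice} give
\begin{equation}\label{list}
\bar k\in\{A,\ B,\ H,\ (8,1),\ 2A,\ 2B,\ 3B,\ 4A\}.
\end{equation}

The program has no flips, as a flipped curve would be a contractible curve of $S$.
Each divisorial contraction increases $k$.
So if $k=\bar k$ and $\Xi=\bar\Xi$, the terminalization of $V$ is $\bar V$.
Its anticanonical class is ample over $\Xi$, so $V=\bar V$.
Terminal Gorenstein points are isolated hypersurface singularities. By Corollary \ref{smooth} $(1)$ we obtain:
\begin{equation}\label{equal}
\text{if $k=\bar k$ and $\Xi=\bar\Xi$, then $V=\bar V$ and $V$ is smooth.}
\end{equation}

\begin{lemma}\label{fano}
Let $V$ be an end with $h(V)>0$ whose Mori model is Fano.
Then either $V=V_{14}$ and $k=H$, or $V=V_3$ and $k=2B$.
\end{lemma}

\begin{proof}
By Lemma \ref{low}, $k\notin\{A,B,2A\}$, so $k^2\ge14$.
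Suppose that $D\ne0$ in (\ref{bound}).
Then $D^2\ge8$, hence $D^2\ge14$ and $\bar k^2\ge56$. So $\bar k=4A=(4,8)$.
Both $k$ and $D$ are then among $(1,7),(2,4),(3,6)$.
The inequality $k+D\le(4,8)$ forces $k=2A$, a contradiction.

Thus $D=0$ and $b_3(\bar V)\ge10$, so $\bar k\in\{A,B,H,2A,2B\}$.
Since $k\le\bar k$ is ample and not $A$, $B$ or $2A$, we get $k=\bar k\in\{H,2B\}$.
By (\ref{equal}), $V$ is a smooth Fano threefold of degree $14$ or a smooth cubic.
Its intermediate Jacobian is $J_0$, and Lemma \ref{cubic} applies.
\end{proof}

\begin{lemma}\label{quintic}
Let $V$ be an end with $h(V)=13$.
Then $J(V)=J_1$, and $V\to\proj^1$ is a quintic del Pezzo fibration extending $F'$, with $k=(x,1)$ and $x\le-2$.
If $x=-2$, then $V$ is smooth, and $(V,S)$ is determined by $(S,C)$.
\end{lemma}

\begin{proof}
By Lemma \ref{fano} we are in the situation of Lemma \ref{delpezzo}.
Proposition \ref{curve} gives an isomorphism $S\to\hat S$ under which $C$ or $\Gamma$ has degree $5$ over $\proj^1$.
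The degrees of $C$ on $F,F'$ are $5,60$, and those of $\Gamma$ are $20,15$.
So $R=C$, and $F$ goes to the fibre class.
By Lemma \ref{lattice} $(2)$, the del Pezzo fibration extends $F'$.
Hence $k=(x,1)$ with $x\equiv3\bmod5$.

\smallskip
\emph{The generic fibre.}
A quintic del Pezzo surface $\Theta$ with a smooth anticanonical curve $\Theta\cap S$ is determined by the restrictions of $-K_\Theta$ and of the conic classes $c_1,\dots,c_5$.
Indeed $-K_\Theta-c_5$ embeds the curve in $\proj^2$, and the four points to be blown up are $-K_\Theta-c_5-c_i$.
The resulting isomorphisms are unique, so they descend to $\C(\proj^1)$.
Thus the generic fibre, with its curve, is determined by $C$.

\smallskip
\emph{The bound on $x$.}
Let $V^*\to\proj^1$ be any projective Gorenstein canonical threefold with this generic fibre, containing $S$ as an anticanonical divisor.
We claim that $k(V^*)=(x^*,1)$ with $x^*\le-2$.
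Otherwise $x^*\ge3$, and after blowing up general fibres of $S$ we may assume that $k(V^*)=B$.
The anticanonical model is then the intersection of a quadric and a cubic in $\proj^5$, with hyperplane section $S$.
A general fibre $\Theta$ is anticanonically embedded in it, because $B-F'$ is not effective.

Fix $S$ and the curve $\Theta\cap S$.
By the previous step, $\Theta$ depends on $4$ parameters.
The quadric is then determined, since restriction identifies the $5$-dimensional spaces of quadrics of $\Theta$ and of $\Theta\cap S$.
The cubic depends on $5-1=4$ further parameters.
These data determine the pencil $|\Theta|$, hence the curve $C$.
But $C$ is very general in a system of dimension $13>8$. This proves the claim.

Applied to $\bar V$, the claim gives $k\le\bar k\le(-2,1)$.
So $k$ is not ample, and $\Xi=\proj^1$.
If $x=-2$, then $V$ is smooth by (\ref{equal}).

\smallskip
\emph{Uniqueness.}
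Take two such fibrations with $x=-2$, and identify their generic fibres.
This gives a rational isomorphism between the two normal bundles of $S$.
Its divisor is a combination of fibres, of total degree $0$.
If this divisor were non-zero, we could glue one fibration near a suitable point of $\proj^1$ to the other elsewhere, and get $x^*>-2$.
So the normal bundles are identified.

Over the local ring of a point of $\proj^1$, embed both fibrations anticanonically in $\proj^5$.
As coordinates use the equation $z$ of $S$, and lifts $y=(y_1,\dots,y_5)$ of one basis of sections on $S$.
The two coordinate systems differ by $y\mapsto y+vz$, with $v\in\C(\proj^1)^5$.
Each integral quadric $q(y)$ of $S$ extends uniquely to a quadric of the generic fibre, and the extension is integral in both systems.
Comparing the terms linear in $z$, we see that $\partial_vq$ is integral.
The special fibre of $S$ is an integral quintic curve cut out by its quadrics, so these have no common vertex.
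Hence $v$ is integral, and the two fibrations coincide.
\end{proof}

We write $V_{dP}$ for the fibration with $x=-2$.

\begin{theorem}\label{twofibres}
Every FM partner $Y$ has a model whose central fibre is
\[
{\rm (I)}\quad\Bl_\Gamma\Bl_CV_{14}\cup_S\proj^3
\qquad\text{or}\qquad
{\rm (II)}\quad\Bl_\Gamma V_3\cup_SV_{dP}.
\]
\end{theorem}

\begin{proof}
We show this for $\cY^0$.
By Lemmas \ref{delpezzo} and \ref{fano}, either $V_-=V_{14}$ and $k_-=(1,7)$, or $V_-=V_3$ and $k_-=(6,2)$.
By Proposition \ref{small}, $h(V_+)$ is $0$ or $13$.

Let $h(V_+)=13$.
By Lemma \ref{quintic}, $k_+=(x,1)$ with $x\le-2$.
By Theorem \ref{surface} and Lemma \ref{sumrule}, $k_-+k_+\ge[\Gamma]=(4,3)$.
This forces $k_-=(6,2)$, $x=-2$ and $\sum D_i=\Gamma$, which is (II).

Let $h(V_+)=0$. Then $k_-+k_+\ge[C]+[\Gamma]=(5,15)$.
Suppose first that $k_-=(6,2)$.
The second coordinate of $\bar k_+$ is then at least $13$.
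By (\ref{list}), $\bar V_+$ is a del Pezzo fibration with $\bar k_+=(1,u)$ and $u\ge17$.
So $-K_{\bar V_+}$ is nef and big, of degree at least $34$.
It contracts no divisor, because ${\rm Pic}(\bar V_+)$ injects into $NS(S)$.
The anticanonical model is therefore terminal, and has a smoothing (\cite{Na}, \cite{JR}).
This smoothing either has Picard number $1$ and index $1$, or has Picard number $2$ and a quintic del Pezzo fibration.
In both cases its degree is at most $22$ (\cite{IP}), a contradiction.

Hence $k_-=(1,7)$ and $\bar k_+\ge k_+\ge(4,8)$.
By (\ref{list}) and (\ref{equal}), $V_+=\proj^3$ and $\sum D_i=C+\Gamma$.
A single blow-up along $C+\Gamma$ would create nodes, against Corollary \ref{smooth} $(1)$.
So the two curves are blown up one after the other.

Suppose that $\Gamma$ is blown up first.
Write an ample class of $Y_0$ as $aH-bE_\Gamma-cE_C$ on $V^0$, using total transforms, and as $a'A$ on $\proj^3$.
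Then $a'>0$ and $c>0$.
The strict transforms of the fibres of $E_\Gamma$ over $C\cap\Gamma$ give $b>c$.
On $S$ we have $aH=b[\Gamma]+c[C]+a'A$.
The first coordinate gives $a>c$, while the functional $u-2x$ gives $a=2c-b<c$.
So $C$ is blown up first, which is (I).
\end{proof}

\subsection{From the central fibre to the partner}

\begin{proposition}\label{local}
Two partners with the same central fibre in Theorem \ref{twofibres} are isomorphic.
\end{proposition}

\begin{proof}
The central fibre $Y_0$ is a $d$-semistable normal crossing variety, and $H^1(S,\cO)=0$.
So every deformation of $Y_0$ is logarithmic, with equation $xy=q$ along $S$ for a function $q$ on the base.
By \cite{KN}, the Kuranishi space $\mathcal M$ is smooth, $q$ is a coordinate, and the logarithmic Kodaira-Spencer map is bijective.
Contraction with $\Omega$ identifies its target with ${\rm Gr}_F^2H^3_{\lim}$.

Let $N_0$ be the logarithm of the monodromy around $q=0$.
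Write the Hodge filtration as $\exp(\frac{\log q}{2\pi i}N_0)\widetilde F$.
By what we have just said, the map
\[
(w,p)\mapsto\bigl(\exp(wN_0)\widetilde F(p),\ e^{-2\pi iw}q(p)\bigr)
\]
is an immersion at the origin of $\C\times\mathcal M$.
So two arcs through the origin of $\mathcal M$ coincide if their periods agree modulo $\exp(\Z N_0)$.

Our two partners give two arcs whose periods differ by an isometry $g$ of $\HH_\Z$.
It remains to show that $\pm g\in\exp(\Z N_0)$.
By the proof of Proposition \ref{curve}, the tubes of either partner generate $\HH'\cap\HH_\Z=T(S)^\vee$.
Hence $N_0$ maps $\HH_\Z$ onto $T(S)\subset T(S)^\vee$, and is not divisible.
So $g$ commutes with $N_0$.
It moves the limit filtration by $\exp(zN_0)$ for some $z\in\C$.

In particular $g$ multiplies $\per$ by a constant.
It acts on $\HH'$ by $\pm1$, say by $+1$, so the constant is $1$.
By Proposition \ref{periods} $(3)$, $g$ is the identity on $\HH''$.
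Being an isometry, it has the form $g=1+N_0\varphi$, with $\varphi$ an endomorphism of $\HH/\HH''=T(S)_\Q$.
Since $\exp(-zN_0)g$ preserves the limit filtration, the period of $S$ is an eigenvector of $\varphi$.
So $\varphi$ is a rational scalar.
It is an integer, because $N_0$ is not divisible.
\end{proof}

\begin{theorem}\label{main}
If $X_L$ is a smooth threefold, then $\FM(X_L)=\{X_L,X_L^\vee\}$.
\end{theorem}

\begin{proof}
By \cite{BC}, $X_L^\vee$ is a smooth threefold derived equivalent to $X_L$.
The two are not isomorphic, since their degrees differ.
By Theorem \ref{twofibres} and Proposition \ref{local}, the geometric generic fibre of $\{X_t\}$ has at most two partners.
Its equations have algebraically independent coefficients.
So the theorem holds for every $L$ which is generic over $\Q$.

Let $L$ be arbitrary and let $Y\in\FM(X_L)$.
By \cite[Theorem 1.1]{Mo}, the equivalence extends to algebraic versal deformations of $X_L$ and $Y$ over a common base.
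Thus $Y$ is a member of a smooth projective family of partners over an \'etale neighbourhood of $L$.
Its geometric generic fibre is that of $\{X_L\}$ or that of $\{X_L^\vee\}$.
The isomorphism respects the polarizations, as the Picard number is $1$.
By the theorem of Matsusaka-Mumford (\cite{MM}), $Y\simeq X_L$ or $Y\simeq X_L^\vee$.
\end{proof}

\section{Remarks on the two partners}

The fibre (I) is obtained from the fibre of Proposition \ref{degeneration} by the flop which transfers $\Gamma$ to the other component.
So (I) belongs to the Grassmannian threefold, and (II) to the Pfaffian.

The difference between them is visible on $S$.
In (I) the curve $C$ lies on $S$, as a multisection of degree $5$ of the pencil $F$.
In (II) it lies on $\Jac^2(S,F')\simeq(S,F)$, where it parametrizes the conic pencils of $V_{dP}$.
An elliptic surface and its $\Jac^2$ define the same isotropic plane in the Mukai lattice.
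So $(S,F)$ and $(S,F')$ are non-isomorphic elliptic partners with the same $1$-dimensional cusp.
This is an instance of the non-injectivity of the map $\mu_1$ of \cite[Sect.4.2]{Ma}.

The theorem verifies the equality of the two numbers for R{\o}dland's family.
It does not construct a correspondence between partners and MUM points for general Calabi-Yau threefolds, and it does not treat twisted partners.

\begin{thebibliography}{HLOY}
\bibitem[AT]{AT} M.~Anel, B.~To\"en, D\'enombrabilit\'e des classes d'\'equivalences d\'eriv\'ees de vari\'et\'es alg\'ebriques, J. Algebraic Geom. 18 (2009).
\bibitem[BCKS]{BCKS} V.~Batyrev, I.~Ciocan-Fontanine, B.~Kim, D.~van Straten, Conifold transitions and mirror symmetry for Calabi-Yau complete intersections in Grassmannians, Nuclear Phys. B 514 (1998).
\bibitem[Bi]{Bi} C.~Birkar, Existence of log canonical flips and a special LMMP, Publ. Math. IH\'ES 115 (2012).
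\bibitem[BC]{BC} L.~Borisov, A.~C\u ald\u araru, The Pfaffian-Grassmannian derived equivalence, J. Algebraic Geom. 18 (2009).
\bibitem[BSS]{BSS} J.-P.~Brasselet, J.~Seade, T.~Suwa, Vector fields on singular varieties, Lecture Notes in Math. 1987, Springer, 2009.
\bibitem[CP]{CP} I.~Cheltsov, Yu.~Prokhorov, Del Pezzo surfaces with infinite automorphism groups, Algebr. Geom. 8 (2021).
\bibitem[CG]{CG} H.~Clemens, P.~Griffiths, The intermediate Jacobian of the cubic threefold, Ann. of Math. 95 (1972).
\bibitem[Cu]{Cu} S.~Cutkosky, Elementary contractions of Gorenstein threefolds, Math. Ann. 280 (1988).
\bibitem[DM]{DM} R.~Donagi, E.~Markman, Spectral covers, algebraically completely integrable Hamiltonian systems, and moduli of bundles, Lecture Notes in Math. 1620, Springer, 1996.
\bibitem[DHT]{DHT} C.~Doran, A.~Harder, A.~Thompson, Mirror symmetry, Tyurin degenerations and fibrations on Calabi-Yau manifolds, arXiv:1601.08110.
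\bibitem[Fr]{Fr} R.~Friedman, A new proof of the global Torelli theorem for $K3$ surfaces, Ann. of Math. 120 (1984).
\bibitem[Fu]{Fu} O.~Fujino, Semi-stable minimal model program for varieties with trivial canonical divisor, Proc. Japan Acad. Ser. A 87 (2011).
\bibitem[GM]{GM} M.~Goresky, R.~MacPherson, Stratified Morse theory, Springer, 1988.
\bibitem[Gr]{Gr} G.-M.~Greuel, Der Gauss-Manin-Zusammenhang isolierter Singularit\"aten von vollst\"andigen Durchschnitten, Math. Ann. 214 (1975).
\bibitem[Ha]{Ha} R.~Hartshorne, Ample subvarieties of algebraic varieties, Lecture Notes in Math. 156, Springer, 1970.
\bibitem[HLOY]{HLOY} S.~Hosono, B.~Lian, K.~Oguiso, S.-T.~Yau, Fourier-Mukai number of a $K3$ surface, CRM Proc. Lecture Notes 38 (2004).
\bibitem[HT]{HT} S.~Hosono, H.~Takagi, Mirror symmetry and projective geometry of Fourier-Mukai partners, arXiv:1410.1254.
\bibitem[IP]{IP} V.~Iskovskikh, Yu.~Prokhorov, Fano varieties, Encyclopaedia Math. Sci. 47, Springer, 1999.
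\bibitem[JR]{JR} P.~Jahnke, I.~Radloff, Terminal Fano threefolds and their smoothings, Math. Z. 269 (2011).
\bibitem[KRS]{KRS} M.~Kapustka, M.~Rampazzo, P.~Samal, The last Picard rank 1 double-mirror Calabi-Yau pair?, arXiv:2609.20704.
\bibitem[KN]{KN} Y.~Kawamata, Y.~Namikawa, Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi-Yau varieties, Invent. Math. 118 (1994).
\bibitem[Ko]{Ko} J.~Koll\'ar, Singularities of the minimal model program, Cambridge Univ. Press, 2013.
\bibitem[Ku1]{Ku1} A.~Kuznetsov, Derived categories of cubic and $V_{14}$ threefolds, Proc. Steklov Inst. Math. 246 (2004).
\bibitem[Ku2]{Ku2} A.~Kuznetsov, Homological projective duality for Grassmannians of lines, arXiv:math/0610957.
\bibitem[LZ]{LZ} X.~Lin, S.~Zhang, Categorical Torelli and Fourier-Mukai partners of hypersurfaces, arXiv:2611.05915.
\bibitem[Lo]{Lo} E.~Looijenga, Isolated singular points on complete intersections, Cambridge Univ. Press, 1984.
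\bibitem[Ma]{Ma} S.~Ma, Fourier-Mukai partners of a $K3$ surface and the cusps of its Kahler moduli, arXiv:0804.4047.
\bibitem[MM]{MM} T.~Matsusaka, D.~Mumford, Two fundamental theorems on deformations of polarized varieties, Amer. J. Math. 86 (1964).
\bibitem[Mo]{Mo} H.~Morimura, Algebraic deformations and Fourier-Mukai transforms for Calabi-Yau manifolds, arXiv:2203.04901.
\bibitem[Mu1]{Mu1} S.~Mukai, On the moduli space of bundles on $K3$ surfaces I, in: Vector bundles on algebraic varieties, Oxford Univ. Press, 1987.
\bibitem[Mu2]{Mu2} S.~Mukai, Curves, $K3$ surfaces and Fano $3$-folds of genus $\le10$, in: Algebraic geometry and commutative algebra I, Kinokuniya, 1988.
\bibitem[Na]{Na} Y.~Namikawa, Smoothing Fano $3$-folds, J. Algebraic Geom. 6 (1997).
\bibitem[Or]{Or} D.~Orlov, Equivalences of derived categories and $K3$ surfaces, J. Math. Sci. 84 (1997).
\bibitem[OR]{OR} J.~Ottem, J.~Rennemo, A counterexample to the birational Torelli problem for Calabi-Yau threefolds, J. Lond. Math. Soc. 97 (2018).
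\bibitem[PS]{PS} M.~Popa, C.~Schnell, Derived invariance of the number of holomorphic $1$-forms and vector fields, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).
\bibitem[Ro]{Ro} E.~R{\o}dland, The Pfaffian Calabi-Yau, its mirror, and their link to the Grassmannian $G(2,7)$, Compositio Math. 122 (2000).
\bibitem[Sai]{Sai} M.~Saito, Mixed Hodge modules, Publ. RIMS 26 (1990).
\bibitem[Sa]{Sa} T.~Sano, On birational boundedness of some Calabi-Yau hypersurfaces, Tohoku Math. J. 75 (2023).
\bibitem[SZ]{SZ} E.~Shinder, Z.~Zhang, L-equivalence for degree five elliptic curves, elliptic fibrations and $K3$ surfaces, arXiv:1907.01335.
\bibitem[St]{St} J.~Steenbrink, Limits of Hodge structures, Invent. Math. 31 (1976).
\bibitem[Ty]{Ty} A.~Tyurin, Fano versus Calabi-Yau, in: The Fano Conference, Univ. Torino, 2004.
\end{thebibliography}

\end{document}
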